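\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\ch}{conv}
\DeclareMathOperator{\cone}{cone}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{observation}[thm]{Observation}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{restated}{Theorem}

\title{Deeper Tverberg Points and Exact Centerpoints in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Tverberg's theorem, any $n$ points in $\R^d$ can be split into $\lceil n/(d+1)\rceil$ parts whose convex hulls share a point. Mulzer and Werner showed how to find $\lceil n/4(d+1)^3\rceil$ such parts deterministically in time $d^{O(\log d)}n$.

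We improve both bounds: we find $\Omega(n/d)$ parts in time $d^{O(1)}n$, as soon as $n$ exceeds a fixed polynomial in $d$. For fixed $d$ and $\eps>0$, we find $(1-\eps)n/(d+1)$ parts in time $O(n)$. Finally, we compute an \emph{exact} centerpoint in time $O(n)$ in every fixed dimension, which was known only for $d\le 2$. All three algorithms are deterministic, and their running times do not depend on the size of the coordinates.
\end{abstract}

\section{Introduction}

A median of $n$ numbers has two useful properties. Every halfline that contains it holds half of the numbers, and the numbers can be paired so that the median lies between the members of each pair. In higher dimensions, these properties lead to two notions of depth.

\begin{definition}
Let $P\subseteq\R^d$ have $n$ points, and let $c\in\R^d$. The \emph{halfspace depth} of $c$ is the least number of points of $P$ in a closed halfspace containing $c$. If it is at least $n/(d+1)$, then $c$ is a \emph{centerpoint}. We call $c$ a \emph{Tverberg point of depth $r$} if $P$ has a partition into at least $r$ sets whose convex hulls all contain $c$.
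\end{definition}

Such a partition certifies that $c$ has halfspace depth at least $r$. Tverberg~\cite{Tve} proved that depth $\lceil n/(d+1)\rceil$ can always be reached. This is best possible for both notions.

In the plane, Jadhav and Mukhopadhyay~\cite{JM} compute a centerpoint in linear time. For fixed $d\ge3$, Chan's randomized algorithm~\cite{Chan} needs $O(n^{d-1})$ time. For large $d$, a line of randomized approximation algorithms begins with Clarkson et al.~\cite{CEMST}, who reach halfspace depth $\Omega(n/d^2)$. Cherapanamjeri~\cite{Che} obtains $\Omega(n/d)$ for a relaxed version of the problem, and Dutta and Pisula~\cite{DP} obtain $\Omega(n/(d\log d\log\log d))$ in weakly polynomial time; see also~\cite{FD}.

For Tverberg points, Miller and Sheehy~\cite{MS} reach depth $n/2(d+1)^2$ in deterministic time $n^{O(\log d)}$. Mulzer and Werner~\cite{MW} reach depth $n/4(d+1)^3$ in deterministic time $d^{O(\log d)}n$, and they ask for an algorithm that is polynomial in $n$ and $d$. Har-Peled and Zhou~\cite{HZ} raise this depth to $(1-\delta)n/2(d+1)^2$, in time $d^{O(\log(d/\delta))}n$. Building on Rolnick and Sober\'on~\cite{RS}, they also give randomized algorithms with depth $\Omega(n/(d^2\log d))$ in weakly polynomial time, and with depth $(1-\delta)n/d(d+1)$ in near-linear time for fixed $d$.

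Very recently, Hajiaghayi~\cite{Haj} gave a Las Vegas algorithm that attains Tverberg's bound for rational input in expected polynomial time. His stated bound is $\widetilde O(N^{1901}L^{150})$, where $N\approx n^2/d$ and $L$ is the input length. This leaves open what can be done deterministically, in time independent of $L$, or in time linear in $n$. Our three theorems meet all of these requirements at once.

\subsection{Tools from Discrete Geometry}

Throughout, $D:=d+1$. We work on a real RAM with square roots, and $\|\cdot\|$ is the Euclidean norm of a vector or the Frobenius norm of a matrix. To give a partition, it suffices to give disjoint subsets, since unused points can join any part.

We use the theorems of Helly, Carath\'eodory and Tverberg, which also hold for multisets~\cite{Mat}. Gaussian elimination reduces a nonnegative combination of $m$ vectors in $\R^k$ to one with at most $k$ terms in time $O(k^3m)$. As in~\cite{MW}, we call this \emph{pruning}. Medians can be found in linear time, and so can solutions to linear programs with a fixed number of variables~\cite{Meg}. In fixed dimension we need two more deterministic results.

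\begin{thm}[Partition theorem~\cite{MatPT}]\label{thm:partition}
Fix $d\ge2$ and $M$, and let $P\subseteq\R^d$ have $n\ge 2M$ points. In time $O(n)$, one can split $P$ into at most $M$ classes of size $O(n/M)$, and enclose each class in a simplex, such that every hyperplane crosses $O(M^{1-1/d})$ of the simplices. The constants in the last two bounds depend only on $d$.
\end{thm}

Here the simplices are relatively open, and they may be unbounded or lower-dimensional. A hyperplane \emph{crosses} a simplex if it meets the simplex without containing it.

\begin{thm}[$\eps$-approximations~\cite{CM}]\label{thm:approx}
Fix $d$ and $\eps>0$, and let $P$ be a multiset of $n$ points in $\R^d$. In time $O(n)$, one can find $Y\subseteq P$ of constant size such that $\bigl||Y\cap W|/|Y|-|P\cap W|/n\bigr|\le\eps$ whenever $W$ is an open halfspace or an intersection of two open halfspaces.
\end{thm}

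\subsection{Our Contribution}

Section~\ref{sec:poly} improves both the depth and the running time in the main theorem of~\cite{MW}.

\begin{thm}\label{thm:poly}
There is an absolute constant $c_0$ with the following property. Given $n$ points in $\R^d$, one can deterministically compute a Tverberg point and a corresponding partition in time $d^{O(1)}n$. The depth is at least $n/(2^{15}(d+1))$ if $n\ge c_0(d+1)^{10}$, and at least $n/(8(d+1)^2)$ otherwise. In both cases, the point has halfspace depth at least $n/(8(d+1))$.
\end{thm}

For integer input, Proposition~\ref{prop:few} extends the depth $\Omega(n/d)$ to all $n$, in deterministic weakly polynomial time. In fixed dimension, the constant factor can be brought arbitrarily close to the optimum (Section~\ref{sec:fixed}).

\begin{thm}\label{thm:fixed}
Fix $d$ and $\eps>0$. Given $n$ points in $\R^d$, one can deterministically compute a Tverberg point of depth $(1-\eps)n/(d+1)$ and a corresponding partition in time $O(n)$.
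\end{thm}

For halfspace depth, no loss is needed at all (Section~\ref{sec:center}).

\begin{thm}\label{thm:center}
Fix $d$. Given a multiset of $n$ points in $\R^d$, one can deterministically compute a centerpoint in time $O(n)$.
\end{thm}

We do not obtain the exact Tverberg depth $\lceil n/(d+1)\rceil$ in linear time. Section~\ref{sec:comparison} compares our bounds with the earlier ones.

\section{A Polynomial Algorithm}\label{sec:poly}

We first transform the points into vectors that are well spread in every direction. Their mean will be the Tverberg point. We then remove one part after another, taking care that the remaining vectors stay well spread.

\subsection{Basic Operations}

The first lemma is a deterministic substitute for splitting a set at random.

\begin{lem}\label{lem:groups}
Let $\phi_1,\dots,\phi_m\in\R^N$ have norm at most $M$ and mean $\bar\phi$, and let $b\ge 2$ be an integer with $m\ge8b^2$. In time $O(N^2m\log b)$, we can find at least $m/(2b)$ disjoint groups of $b$ vectors, such that the mean of each group is within $4M\sqrt{N/b}$ of $\bar\phi$.
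\end{lem}

\begin{proof}
Drop fewer than $2b$ vectors, and divide the others arbitrarily into an even number $t$ of groups of size $b$. This moves the overall mean by at most $8bM/m\le M/b$. Let $V\le M^2$ be the average squared distance of the group means from the new overall mean. We reduce $V$ in rounds.

Take a coordinate in which the group means have variance at least $V/N$. Split the groups at the median of this coordinate, and pair the lower half with the upper half. If $x,y$ denote the two means of a pair, then $\sum\|x-y\|^2\ge tV/N$. Replacing both $x$ and $y$ by their midpoint, in all pairs, would therefore decrease $V$ by at least $V/(2N)$.

To imitate this, match the vectors of the two groups arbitrarily, and let $\delta_1,\dots,\delta_b$ be the differences. Choose signs greedily, so that each $\pm\delta_i$ has nonpositive inner product with the sum of its predecessors. Then $\|\sum\pm\delta_i\|^2\le4M^2b$. After swapping the vectors with a minus sign, the two means lie symmetrically around the midpoint, at squared distance at most $M^2/b$ from it. So the new value of $V$ is at most $(1-1/(2N))V+M^2/b$.

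A round takes time $O(Nm)$, and after $\lceil2N\ln b\rceil$ rounds we have $V\le3NM^2/b$. By Markov's inequality, at least $2t/3\ge m/(2b)$ group means are within $3M\sqrt{N/b}$ of the overall mean.
\end{proof}

Next, we fit a linear map to data with a few outliers. For an integer $k\ge 1$, put
\[
\eta:=2^{-19}k^{-8},\qquad K:=25k^3 .
\]
Given $m$ pairs of vectors $(x_i,y_i)$ and a linear map $B$, let $s(B)$ be the $\lceil\eta m\rceil$-th largest of the \emph{residuals} $\|y_i-Bx_i\|$.

\begin{lem}\label{lem:fit}
Suppose that the $x_i$ and $y_i$ have dimension at most $k$, that $\|x_i\|=1$, and that $\frac1m\sum x_ix_i^T\succeq\Id/(2k)$. In time $k^{O(1)}m$, we can find a linear map $A$, a number $s\ge0$, and a set $J$ of all but at most $\eta m$ indices, such that
\begin{enumerate}
\item[(a)] $\sum_{i\in J}(y_i-Ax_i)x_i^T=0$, and $\|y_i-Ax_i\|\le s$ for all $i\in J$;
\item[(b)] $s\le Ks(B)$ for every linear map $B$, and $\|A\|\le Ks(0)$.
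\end{enumerate}
\end{lem}

\begin{proof}
Call an index set $J$ \emph{good} if the mean of $x_ix_i^T$ over $J$ is $\succeq\Id/(4k)$. Its least-squares fit is $A_J:=(\sum_Jy_ix_i^T)(\sum_Jx_ix_i^T)^{-1}$. For every $B$, this formula gives
\begin{equation}\label{eq:ls}
\|A_J-B\|\le4k\max_{i\in J}\|y_i-Bx_i\| .
\end{equation}

We first find a map $A_0$ with $\|A_0-B\|\le4k^2s(B)$ for all $B$. Let $b:=256k^4$, so that $\eta=1/(8b^2)$. If $m<8b^2$, then $s(B)$ is the largest residual, and the fit to all indices will do. Otherwise, Lemma~\ref{lem:groups}, applied to the matrices $x_ix_i^T$, gives at least $m/(2b)$ good groups. Let $A_0$ be the entrywise median of their fits. For any $B$, fewer than $\eta m$ groups, hence fewer than half of them, contain a residual above $s(B)$. By~\eqref{eq:ls}, every entry of $A_0-B$ has absolute value at most $4ks(B)$, as needed.

It follows that $s(A_0)\le5k^2s(B)$. Let $J$ consist of the indices whose residual under $A_0$ is at most $s(A_0)$. This set is good, as $\eta\le1/(4k)$. Put $A:=A_J$ and $s:=5ks(A_0)$. By~\eqref{eq:ls} we have $\|A-A_0\|\le4ks(A_0)$, and (a) and (b) follow.
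\end{proof}

\subsection{Isotropic Position and a Simple Algorithm}

We use an approximate form of the \emph{radial isotropic position} of Barthe~\cite{Bar} and Forster~\cite{For}, which Cherapanamjeri~\cite{Che} connected to centerpoints. Strongly polynomial algorithms for it are known~\cite{DTK,DR}, but they are not linear in the number of vectors. The potential and the two cases below follow Diakonikolas, Tzamos and Kane~\cite{DTK}. Lemma~\ref{lem:fit} makes the number of steps independent of the number of vectors.

\begin{lem}\label{lem:iso}
Given $m$ nonzero vectors in $\R^k$, we can find one of the following in time $k^{O(1)}m$:
\begin{enumerate}
\item[(i)] a subspace of some dimension $1\le j<k$ that contains at least $jm/k$ of the vectors;
\item[(ii)] an invertible linear map such that the images $u_i$, scaled to unit length, satisfy $\frac1m\sum u_iu_i^T\succeq\Id/(2k)$.
\end{enumerate}
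\end{lem}

\begin{proof}
We use the following parameters, all of which are $k^{-O(1)}$:
\[
g:=\frac1{3k^2},\quad \gamma:=\frac{\eta}{kK},\quad \Delta_0:=\frac{\eta\gamma^2}{2kK^2},\quad \beta:=\frac{g\Delta_0}{100},\quad \sigma:=\frac{g\beta^2}4 .
\]
Let $u_i$ be the current unit vectors and $G:=\frac1m\sum u_iu_i^T$ their second moment. We describe a step that takes time $k^{O(1)}m$, and that either stops or decreases $\|G\|^2$ by at least $\sigma^2$. Since $\|G\|^2\le1$, this proves the lemma.

Using Jacobi rotations~\cite{GVL}, we change the orthonormal basis until the diagonal part $\Lambda$ of $G$ satisfies $\|G-\Lambda\|\le\sigma$. Each rotation multiplies $\|G-\Lambda\|^2$ by at most $1-1/k^2$, so $k^{O(1)}$ rotations suffice. If all diagonal entries are at least $2/(3k)$, then (ii) holds.

Otherwise, since $G$ has trace $1$, there is an interval $(\tau,\tau+g)\subseteq[2/(3k),1/k]$ that contains no diagonal entry and has entries on both sides. Write $u_i=(x_i,y_i)$, where $x_i$ consists of the $j$ coordinates whose entries are at least $\tau+g$. The remaining entries are at most $1/k-g$, so the $x$-block of $\Lambda$ has trace at least $j/k+g$.

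Say that a symmetric matrix $E$ \emph{shifts} $\Delta$ if its $x$-block is negative semidefinite with trace $-\Delta$, and its $y$-block is positive semidefinite with trace $\Delta$. In this case,
\begin{equation}\label{eq:shift}
\langle\Lambda,E\rangle\le-g\Delta .
\end{equation}

\emph{Case 1: $\frac1m\sum\|x_i\|^2\|y_i\|^2\ge\beta^2$.}
Multiply the $y$-coordinates by $\sqrt{1+\sigma}$ and renormalize. Each $u_i$ moves by at most $\sigma/2$, and $\|y_i\|^2$ grows by at least $\sigma\|x_i\|^2\|y_i\|^2/2$. So the change $E$ of $G$ has norm at most $\sigma$ and shifts at least $\sigma\beta^2/2$. By~\eqref{eq:shift},
\[
\|G+E\|^2\le\|G\|^2-g\sigma\beta^2+3\sigma^2=\|G\|^2-\sigma^2 .
\]

\emph{Case 2: otherwise.}
Now $\frac1m\sum\|x_i\|\|y_i\|\le\beta$. Let $I:=\{i:\|x_i\|\ge\|y_i\|\}$. Put $u_i^\circ:=(x_i,0)/\|x_i\|$ for $i\in I$, and $u_i^\circ:=(0,y_i)/\|y_i\|$ for $i\notin I$. Then $\|u_i-u_i^\circ\|\le2\|x_i\|\|y_i\|$, so the second moment $G^\circ$ of the $u_i^\circ$ satisfies $\|G^\circ-\Lambda\|\le5\beta$. Hence its $x$-block is $\succeq\Id/(2k)$, and the trace of this block is $|I|/m\ge j/k+g/2$.

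Apply Lemma~\ref{lem:fit} to the pairs $(\hat x_i,\hat y_i):=(x_i,y_i)/\|x_i\|$ for $i\in I$. If $s=0$, the graph of $A$ contains $|J|\ge jm/k$ of the vectors, which gives (i). So let $s>0$. As $\|\hat y_i\|\le2\|x_i\|\|y_i\|$ and $|I|\ge m/k$, Markov's inequality gives $s(0)\le2\beta k/\eta$. By (b), both $s$ and $\|A\|$ are at most $\gamma$. Put $t:=\gamma/s\ge1$, apply the map
\[
(x,y)\mapsto\bigl(x,\;t(y-Ax)\bigr),
\]
and renormalize. We compare the new second moment $G'$ with $G^\circ$.

For $i\notin I$, the new vector is parallel to $(x_i/t,\,y_i-Ax_i)$. Its distance from $u_i^\circ$ is thus at most $3\|x_i\|/\|y_i\|\le6\|x_i\|\|y_i\|$. So these indices contribute at most $12\beta$ to $\|G'-G^\circ\|$.

For $i\in I$, put $e_i:=t(\hat y_i-A\hat x_i)$ and $\delta_i:=\|e_i\|^2/(1+\|e_i\|^2)$. These indices contribute a matrix $E$ that shifts $\Delta:=\frac1m\sum_I\delta_i$. By (a), $\|e_i\|\le\gamma$ on $J$. By (b) with $B=A$, at least $\eta m/k$ indices have $\|e_i\|\ge\gamma/K$. Therefore
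\[
\Delta_0\le\Delta\le\eta+\gamma^2 .
\]
The off-diagonal block of $E$ is $\frac1m\sum_I(1-\delta_i)e_i\hat x_i^T$. Since $\sum_Je_i\hat x_i^T=0$, the terms from $J$ add up to norm at most $\gamma^3$. Each other term has norm at most $\sqrt{\delta_i}/m$, so by Cauchy--Schwarz these add up to at most $\sqrt{\eta\Delta}$. Thus
\[
\|E\|^2\le2\Delta^2+4\gamma^6+4\eta\Delta\le9\eta\Delta\le g\Delta .
\]
Now~\eqref{eq:shift} gives $\|\Lambda+E\|^2\le\|G\|^2-g\Delta_0$. As $\|G'-(\Lambda+E)\|\le17\beta$, we conclude that $\|G'\|^2\le\|G\|^2-100\beta+51\beta\le\|G\|^2-\sigma^2$.
\end{proof}

We apply Lemma~\ref{lem:iso} to the vectors $(p,1)\in\R^D$ for $p\in P$. Whenever it returns a subspace, we continue with the vectors in that subspace. After at most $D$ calls, we reach outcome (ii) with $m\ge kn/D$ vectors in some dimension $k\le D$. One more linear map, obtained from a Cholesky decomposition, turns them into vectors $u_1,\dots,u_m\in\R^k$ with
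\begin{equation}\label{eq:iso}
\frac1m\sum_i u_iu_i^T=\Id,\qquad\|u_i\|^2\le\kappa:=2k .
\end{equation}
Let $z:=\frac1m\sum u_i$. Undoing the linear maps takes $z$ to a positive combination of vectors $(p,1)$, that is, to a positive multiple of some $(c,1)$. This point $c$ is our output. Any nonnegative combination of some $u_i$ that equals $z$ yields a convex combination of the corresponding points that equals $c$.

\begin{observation}\label{obs:absorb}
Let $R$ be a set of indices and $\mu>0$. Suppose that $H:=\sum_Ru_iu_i^T\succeq(\mu/2)\Id$, and that $e:=\mu z-\sum_Ru_i$ has norm at most $\mu/(4\sqrt\kappa)$. Then the numbers $\lambda_i:=1+u_i^TH^{-1}e$ lie in $[1/2,3/2]$, and $\sum_R\lambda_iu_i=\mu z$.\qed
\end{observation}

Removing simplices greedily, as in~\cite{RS}, already gives a polynomial algorithm.

\begin{cor}\label{cor:simple}
The point $c$ has halfspace depth at least $n/(8D)$. A partition of depth $n/(8D^2)$ for $c$ can be found in time $d^{O(1)}n^2$.
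\end{cor}

\begin{proof}
If we delete any $m/(4\kappa)=m/(8k)$ or fewer vectors, Observation~\ref{obs:absorb} applies to the rest with $\mu=m$. So $c$ lies in the convex hull of the remaining points, which gives the first claim. For the second, prune the combination to at most $k$ vectors, remove these, and repeat. This succeeds more than $m/(8k^2)$ times.
\end{proof}

\subsection{An Improved Approximation Factor}

The greedy method may lose a factor of $k$, because a single part may use $k$ vectors from a halfspace that has few of them. The next lemma prevents this. Given any ranking of the vectors, it finds a part that takes only its share of each initial segment. The proof is a walk in the style of Beck and Fiala~\cite{BF}, in which the later vectors compensate for the rounding of the earlier ones.

\begin{lem}\label{lem:prefix}
Let $v_1,\dots,v_m$ span $\R^k$, let $H:=\sum v_iv_i^T$, and suppose that $v_i^TH^{-1}v_i\le\alpha$ for all $i$. In time $m^{O(1)}$, we can find $\lambda\ge0$ with $\sum\lambda_iv_i=\sum v_i$ such that, for every $h$, at most $197\alpha h+2$ of $\lambda_1,\dots,\lambda_h$ are nonzero.
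\end{lem}

\begin{proof}
We may assume that $H=\Id$ and $\alpha\le1$. We start with $\lambda=(1,\dots,1)$ and go through stages $h=1,\dots,m$. In stage $h$, an index $i\le h$ is \emph{floating} if $0<\lambda_i<2/\alpha$, and an index $i>h$ is a \emph{helper} if $|\lambda_i-1|<1/2$. Only these two kinds of coordinates move, and they stop at the ends of their intervals. We keep $\sum\lambda_iv_i$ fixed and maintain
\begin{equation}\label{eq:inv}
\sum_{i\le h}\lambda_i\le\frac{3h}2,\qquad
\Psi:=\sum_{i>h}(\lambda_i-1)^2-4\alpha\sum_{i\le h}\lambda_i^2\le0 .
\end{equation}
Both inequalities remain true when $h$ increases.

By~\eqref{eq:inv} and $\lambda_i\le2/\alpha$, we have $\sum_{i>h}(\lambda_i-1)^2\le12h$. So all but at most $49h$ indices are helpers. Let $H'$ be the sum of $v_iv_i^T$ over the helpers. Then $\Id-H'$ is positive semidefinite with trace at most $49\alpha h$, and $H'-\Id/2$ has at most $98\alpha h$ negative eigenvalues. By diagonalizing this quadratic form, we find a subspace $V$ of codimension at most $98\alpha h$ on which $x^TH'x\ge\|x\|^2/2$.

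The subspace $H'V$ has the same codimension, and the helpers can represent its elements cheaply. Indeed, let $e=H'x$ with $x\in V$. Then $e=\sum w_iv_i$, summed over the helpers, where $w_i:=\langle v_i,x\rangle$. Moreover, $\|w\|^2=x^Te\le\sqrt2\,\|w\|\|e\|$, so $\|w\|^2\le2\|e\|^2$.

Let $T$ be the set of floating indices, and suppose that $|T|\ge196\alpha h+2$. The vectors $y\in\R^T$ with $\sum y_i=0$ and $\sum y_iv_i\in H'V$ form a space of dimension at least $|T|/2$. Over an orthonormal basis of this space, the values $\|\sum y_iv_i\|^2$ add up to at most $\sum_T\|v_i\|^2\le\alpha|T|$. So one basis vector $y$ has $\|\sum y_iv_i\|^2\le2\alpha$. Extend it to the helpers so that $\sum y_iv_i=0$ overall. The new entries have squared norm at most $4\alpha$.

Thus $\Psi$ is concave along the line $\lambda+ty$, and in one of the two directions it never increases. We move in that direction until a floating index or a helper reaches the end of its interval. This preserves~\eqref{eq:inv}. Each index is stopped at most twice, so there are at most $2m$ moves in total.

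The stage ends when $|T|<196\alpha h+2$. By~\eqref{eq:inv}, at most $3\alpha h/4$ coordinates equal $2/\alpha$. All others among the first $h$ are zero, and they never move again.
\end{proof}

\begin{restated}[Theorem~\ref{thm:poly}, restated]
Given $n$ points in $\R^d$, one can deterministically compute a point of halfspace depth at least $n/(8D)$, and a Tverberg partition for it, in time $d^{O(1)}n$. The depth is at least $n/(2^{15}D)$ if $n\ge c_0D^{10}$, and at least $n/(8D^2)$ otherwise.
\end{restated}

\begin{proof}
By Corollary~\ref{cor:simple}, it remains to find the partition for $n\ge c_0D^{10}$. Consider the vectors $\phi_i:=(u_i,u_iu_i^T)$ of dimension $N:=k+k^2$. By~\eqref{eq:iso}, they have norm at most $M:=2\kappa$ and mean $\bar\phi=(z,\Id)$. Put
\[
q:=3600\kappa,\qquad b:=256\kappa M^2(16N+2q)=O(k^5).
\]
Since $m\ge kn/D\ge c_0k^{10}$, a suitable $c_0$ ensures that $m\ge8b^2$. Lemma~\ref{lem:groups} gives at least $m/(2b)$ groups of size $b$, which we treat separately.

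Let $R$ be what is left of a group, let $\mu:=|R|$, and put $W:=\sum_R(\phi_i-\bar\phi)$. Suppose that $\mu\ge b/2$ and $\|W\|\le\mu/(8\sqrt\kappa)$. We show how to remove a set $X$ of $q$ indices that contains a part, while $\|W\|^2$ grows by at most $4M^2q^2$.

Sort $R$ by decreasing score $s_i:=-\langle W,\phi_i-\bar\phi\rangle$, and identify it with $[\mu]=\{1,\dots,\mu\}$ in this order. Set aside the first $\lfloor\mu/(8\kappa)\rfloor$ indices. Observation~\ref{obs:absorb} applies to the others, and the resulting vectors $v_i:=\lambda_iu_i$ satisfy the hypothesis of Lemma~\ref{lem:prefix} with $\alpha=18\kappa/\mu$. We obtain a set $S\subseteq R$ with $z\in\cone\{u_i:i\in S\}$ and
\[
|S\cap[h]|\le qh/\mu\qquad\text{for all }h .
\]
Indeed, the left side is zero for $h\le\mu/(8\kappa)$, and for larger $h$ we have $197\alpha h+2\le3562\kappa h/\mu$.

Extend $S$ to a set $X$ of size $q$ by adding the last indices of $R\setminus S$. If $[h]$ contains an added index, then all indices after $h$ are in $X$, so $|X\cap[h]|=q-(\mu-h)\le qh/\mu$. Thus $X$ obeys the same bound as $S$. Summation by parts gives
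\[
\sum_{i\in X}s_i-\frac q\mu\sum_{i\in R}s_i=\sum_{h<\mu}\Bigl(|X\cap[h]|-\frac{qh}\mu\Bigr)(s_h-s_{h+1})\le0 .
\]
Since $\sum_Rs_i=-\|W\|^2\le0$, the vector $\sum_X(\phi_i-\bar\phi)$ has nonnegative inner product with $W$. Its norm is at most $2Mq$, so removing $X$ increases $\|W\|^2$ by at most $4M^2q^2$.

Initially, $\|W\|^2\le16M^2Nb$. As long as $\mu\ge b/2$, at most $b/(2q)$ sets have been removed, and hence
\[
\|W\|^2\le M^2b(16N+2q)=\frac{b^2}{256\kappa}\le\frac{\mu^2}{64\kappa}.
\]
So each group yields at least $b/(2q)$ parts, in time $k^{O(1)}$. In total we get at least $m/(4q)=m/(28800k)\ge n/(2^{15}D)$ parts.
\end{proof}

\subsection{Few Points}

If the running time may depend on the length of the coordinates, the restriction on $n$ can be dropped. We use the following guarantee of Vaidya's cutting-plane method~\cite{Vai}, in which $a$ is an absolute constant. The method starts from a simplex containing $[-1,1]^N$, and it maintains a polytope with at most $aN$ inequalities. In each iteration, it either deletes an inequality, or it names a point $\theta_0$, receives a vector $v\ne0$, and adds an inequality $\langle v,\theta\rangle\le t$ with $t\ge\langle v,\theta_0\rangle$. For any $\rho\in(0,1/2)$, the volume falls below $\rho^N$ after a number of operations polynomial in $N$ and $\log(1/\rho)$.

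\begin{prop}\label{prop:few}
Given $n$ points in $\mathbb Z^d$ with $L$-bit coordinates, a Tverberg point of depth $n/(aD)$ and a corresponding partition can be found deterministically with $(ndL)^{O(1)}$ arithmetic operations.
\end{prop}

\begin{proof}
We may assume that $r:=\lceil n/(aD)\rceil\ge2$. Put $N:=(r-1)D$, so that $aN<n$. Following Sarkaria~\cite{Sar}, let $t_1,\dots,t_{r-1}$ be the standard basis of $\R^{r-1}$, let $t_r:=-\sum_{j<r}t_j$, and associate with each point $p$ the vectors $(p,1)\otimes t_j\in\R^N$. They sum to zero. When the method names $\theta_0$, we pick a point that is not responsible for any current inequality, and we return one of its vectors $v$ with $\langle v,\theta_0\rangle\ge0$.

Let $V$ be the set of returned vectors whose inequalities are present at the end. The final polytope contains all $\theta\in[-1,1]^N$ with $\langle v,\theta\rangle\le0$ for every $v\in V$. If $0\notin\ch(V)$, then by integrality the distance from $0$ to $\ch(V)$ is at least $2^{-(NL)^{O(1)}}$, and the polytope contains a ball whose radius has a bound of the same form. For a suitable $\rho$, this is impossible.

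So linear programming gives a convex combination $\sum\lambda_p\,(p,1)\otimes t_{j(p)}=0$ in which each point occurs at most once. Then $\sum_{j(p)=j}\lambda_p(p,1)$ is the same nonzero vector for all $j$. This gives the point and the partition.
\end{proof}

\section{Nearly Optimal Depth in Fixed Dimension}\label{sec:fixed}

From now on, $d$ is fixed. The median settles $d=1$, so in this section let $d\ge2$. Apply Theorem~\ref{thm:partition} with a large constant $M$, and let $P_1,P_2,\dots$ be the classes. Let $K_i$ be the closure of the simplex of $P_i$, intersected with a box containing $P$. This polytope has $O(1)$ vertices, independently of $M$.

Call a sequence $(i_1,\dots,i_D)$ of classes \emph{safe} for a point $c$ if $c\in\ch(x_1,\dots,x_D)$ for all choices $x_l\in K_{i_l}$. It suffices to test vertices, because an open halfspace that meets $K_i$ contains one of its vertices. The next lemma is a simple case of semialgebraic regularity; compare~\cite{FPS}.

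\begin{lem}\label{lem:safe}
Fix $c$, and draw $p_1,\dots,p_D$ independently and uniformly from $P$. The probability that $c\in\ch(p_1,\dots,p_D)$, although the sequence of their classes is not safe for $c$, is $O(M^{-1/d})$.
\end{lem}

\begin{proof}
Number the vertices of each $K_i$, with repetitions, so that all lists have the same length $O(1)$. Fix numbers $a_1,\dots,a_D$, and let $w_l$ be vertex number $a_l$ of the polytope of $p_l$. Replace $p_l$ by $w_l$ for $l=1,\dots,D$ in turn. By a union bound, it suffices to bound the probability that $c$ leaves the convex hull in a given step $l$.

Condition on all points except $p_l$, and let $Q:=\{w_1,\dots,w_{l-1},p_{l+1},\dots,p_D\}$. The set of all $x$ with $c\in\ch(Q\cup\{x\})$ is either $\R^d$ or $c+\cone(c-Q)$. So it is an intersection of $O(1)$ closed halfspaces. If it contains $p_l$ but not $w_l$, one of the bounding hyperplanes crosses the simplex of $p_l$. This has probability $O(M^{-1/d})$.
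\end{proof}

Let $\nu(c)$ be the value of the following linear program. Give nonnegative weights to the sequences that are safe for $c$, and maximize their sum, such that each class $P_i$ is used with total weight at most $|P_i|$, counted with multiplicity.

\begin{lem}\label{lem:lp}
If $M$ is large enough in terms of $d$ and $\eps$, then some point $c$ has $\nu(c)\ge(1-\eps/2)n/D$.
\end{lem}

\begin{proof}
Suppose not. By duality, for every $c$ there is a weight function $w^c\colon P\to[0,1]$, constant on each class and with mean below $(1-\eps/2)/D$, under which every safe sequence has weight at least $1$.

We use a sample compression argument. Draw $m=rD$ points independently and uniformly from $P$, where $r\ge4d/\eps$ is a large constant. There are at most $m^{dD}$ ways to select $d$ disjoint $D$-tuples of indices. For each selection whose $d$ convex hulls intersect, let $c$ be the lexicographically smallest common point. It is independent of the points that were not selected. Consider two events for these other points.
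\begin{enumerate}
\item[(1)] Their total weight under $w^c$ is at least $(1-\eps/4)r$. By Hoeffding's inequality, this has probability at most $\exp(-\eps^2r/(8D))$.
\item[(2)] Some $D$ of them have $c$ in their convex hull, but their classes are not safe for $c$. By Lemma~\ref{lem:safe}, this has probability $O(m^DM^{-1/d})$.
\end{enumerate}
Choose first $r$ and then $M$ large enough. Then there is a sample in which neither event occurs for any selection.

By the theorems of Tverberg and Carath\'eodory, this sample splits into $r$ parts of size $D$ with intersecting hulls. The lexicographically smallest common point $c$ is already the lexicographically smallest common point of some $d$ of the parts~\cite[Lemma~8.1.2]{Mat}. Since (2) fails, the other $r-d$ parts are safe for $c$. Their total weight is then at least $r-d\ge(1-\eps/4)r$, so (1) occurs, a contradiction.
\end{proof}

\begin{restated}[Theorem~\ref{thm:fixed}, restated]
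For fixed $d$ and $\eps>0$, a Tverberg point of depth $(1-\eps)n/D$ and a corresponding partition can be computed deterministically in time $O(n)$.
\end{restated}

\begin{proof}
The safe sequences for $c$ depend only on which simplices spanned by vertices of the $K_i$ contain $c$, and lying in more of them can only help. There are $O(1)$ such simplices. So we can maximize $\nu$ in constant time, by trying one point from each nonempty intersection.

Round an optimal solution down, and fill each sequence as many times as its weight indicates, using fresh points of its classes. This takes time $O(n)$ and gives at least $(1-\eps/2)n/D-M^D$ parts. That suffices unless $n$ is bounded by a constant, in which case we use brute force.
\end{proof}

\section{Exact Centerpoints}\label{sec:center}

Like Jadhav and Mukhopadhyay~\cite{JM}, we replace the input by a smaller multiset whose centerpoints are also centerpoints of the input. We first inspect a sample. If it reveals no centerpoint, then $P$ falls into $D$ classes of almost equal size, and we show that nearly all points of a class can be moved to a single location.

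Let $\eps>0$ be sufficiently small in terms of $d$. In bounds such as $O(\eps n)$, the constants depend only on $d$. Take $Y$ from Theorem~\ref{thm:approx}, and call $Z\subseteq Y$ \emph{large} if $|Z|\ge(1-1/D-\eps)|Y|$. Then:
\begin{equation}\label{eq:light}
\text{if a closed halfspace $H$ has $|H\cap P|<n/D$, then $Y\setminus H$ is large.}
\end{equation}
Thus a point that lies in the hulls of all large sets is a centerpoint. We can look for one in constant time, so we assume that there is none.

\subsection{Frames}

A \emph{frame} consists of large sets $Z_1,\dots,Z_D$ and affine functions $g_1,\dots,g_D$, such that $g_1+\dots+g_D=1$ identically and $g_k\le0$ on $Z_k$. If $D$ polytopes have no common point, Farkas' lemma gives affine functions that sum to $1$ and are nonpositive on the respective polytopes. Hence, by Helly's theorem, a frame exists, and we can find one in constant time.

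The \emph{classes} of a frame are
\[
A_k:=\{p\in P: g_l(p)\le0\text{ for all }l\ne k\}.
\]
Each $g_k$ is positive on at most $(1/D+2\eps)n$ points of $P$, and at every point some $g_k$ is positive. So at most $2D\eps n$ points make two functions positive. All other points lie in exactly one class, and $|A_k|=n/D\pm O(\eps n)$.

\begin{lem}\label{lem:transversal}
Every frame has a unique \emph{center} $o$ with $g_k(o)=1/D$ for all $k$. Any points $a_1\in A_1,\dots,a_D\in A_D$ span a simplex with $o$ in its interior. Let $\xi_1,\dots,\xi_D$ be the barycentric coordinates for this simplex, and let $p\in A_k$. Then $\xi_k(p)>0$, and the ratio $\xi_j(p)/\xi_j(o)$ is maximal only for $j=k$.
\end{lem}

\begin{proof}
The matrix $\Gamma:=(g_l(a_k))_{l,k}$ has column sums $1$ and nonpositive entries off the diagonal. For $x\in\R^D$ and $L:=\{k:x_k\le0\}$, this gives
\[
\sum_{l\in L}(\Gamma x)_l\le\sum_{k\in L}x_k\le0 .
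\]
So $\Gamma x=0$ implies $x\ge0$, and likewise $-x\ge0$. Thus $\Gamma$ is invertible. It follows that the $a_k$ are affinely independent, that $g=\Gamma\xi$, and that $o$ exists and is unique. The inequality also shows that if all entries of $\Gamma x$ are positive, then so are all entries of $x$. Hence $o$ is an interior point.

Let $t\ge1$ be the largest ratio, attained at $j$. The vector $x:=t\xi(o)-\xi(p)$ is nonnegative and has $x_j=0$. Therefore $0\ge(\Gamma x)_j=t/D-g_j(p)$. So $g_j(p)>0$, which forces $j=k$.
\end{proof}

We fix one frame $g$, with classes $A_k$ and center $o$. All other frames have essentially the same classes.

\begin{lem}\label{lem:unique}
Every frame $g'$ can be renumbered so that its classes satisfy $|A_k\cap A'_k|\ge n/D-O(\eps n)$ for all $k$.
\end{lem}

\begin{proof}
All row and column sums of the matrix $(|A_k\cap A'_j|)$ are $n/D\pm O(\eps n)$. By Hall's theorem, we can renumber $g'$ so that there are points $a_k\in A_k\cap A'_k$. Apply Lemma~\ref{lem:transversal} to these points for both frames, and let $o'$ be the center of $g'$. If $p\in A_k\cap A'_j$ with $j\ne k$, then $\xi_k(p)$ and $\xi_j(p)$ are positive, and
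\[
\frac{\xi_k(o)}{\xi_j(o)}<\frac{\xi_k(p)}{\xi_j(p)}<\frac{\xi_k(o')}{\xi_j(o')}.
\]
So if we order the indices by $\xi_k(o')/\xi_k(o)$, the matrix is triangular. One row then has only its diagonal entry, which must be $n/D\pm O(\eps n)$, and the rest of that column sums to $O(\eps n)$. Delete this row and column, and repeat.
\end{proof}

The renumbering can be read off from the sample. Say that a large set $Z$ has \emph{type} $k$ if $g_k$ is positive on more than $|Y|/(2D)$ points of $Y\setminus Z$.

\begin{observation}\label{obs:type}
In a frame that is numbered as in Lemma~\ref{lem:unique}, the set $Z'_j$ has type $k$ if and only if $j=k$.
\end{observation}

\begin{proof}
The set $Y\setminus Z'_j$ has at most $(1/D+\eps)|Y|$ points. It contains all points of $Y$ at which $g_j$ and $g'_j$ are both positive, and there are at least $(1/D-O(\eps))|Y|$ of these. Finally, only $O(\eps)|Y|$ points of $Y$ make two functions of $g$ positive.
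\end{proof}

\subsection{Stable Points and the Algorithm}

Call $p\in A_k$ \emph{unstable} if there are large sets $Z'_1,\dots,Z'_D$, with $Z'_1$ of type $k$, such that
\[
\ch(Z'_1\cup\{p\})\cap\ch(Z'_2)\cap\dots\cap\ch(Z'_D)=\emptyset .
\]
Otherwise, $p$ is \emph{stable}. Since $Y$ has constant size, this can be tested in constant time per point.

\begin{lem}\label{lem:stable}
There are only $O(\sqrt\eps\,n)$ unstable points.
\end{lem}

\begin{proof}
Fix $k$, and let $\rho$ be the fraction of $A_k$ that is unstable. For each unstable $p\in A_k$, Farkas' lemma gives a frame $g^p$, which we number as in Lemma~\ref{lem:unique}. By Observation~\ref{obs:type}, we have $g^p_k(p)\le0$.

Let $m:=\lceil\eps^{-1/2}\rceil$. Draw $p_1,\dots,p_m\in A_k$, and $a_l\in A_l$ for each $l\ne k$, all independently and uniformly. Put $T:=\{a_l:l\ne k\}$. Call an index $i$ \emph{exposed} if $p_i$ is unstable and each of the other drawn points has the same class under $g^{p_i}$ as under $g$. By Lemma~\ref{lem:unique}, each index is exposed with probability at least $\rho(1-O(m\eps))\ge\rho/2$. We claim that at most $d$ indices can be exposed. This gives $\rho\le2d/m$, and the lemma follows.

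Take barycentric coordinates $\xi$ for $T$ and an arbitrary $a_k\in A_k$. For a point $x$ with $\xi_k(x)>0$, put $y_l(x):=\xi_l(x)/\xi_k(x)$ for $l\ne k$. By Lemma~\ref{lem:transversal}, this is defined for all $p_j$. Such a point $x$ lies in $\ch(T\cup\{p_j\})$ if and only if $y_l(x)\ge y_l(p_j)$ for all $l\ne k$.

Let $i$ be exposed, and let $o_i$ be the center of $g^{p_i}$. By Lemma~\ref{lem:transversal}, $o_i$ is interior to $\ch(T\cup\{p_j\})$ for every $j\ne i$. In particular, $\xi_k(o_i)>0$. But $o_i\notin\ch(T\cup\{p_i\})$, since $g^{p_i}_k$ is nonpositive on this simplex. Hence there is an $l\ne k$ with
\[
y_l(p_i)>y_l(o_i)\ge y_l(p_j)\qquad\text{for all }j\ne i .
\]
Each of the $d$ values of $l$ can serve at most one index $i$, which proves the claim.
\end{proof}

\begin{lem}\label{lem:rep}
For each $k$, we can find in time $O(n)$ a point $v_k$ that lies in $\ch(Z\cup\{p\})$ for every large $Z$ and every stable $p\in A_k$.
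\end{lem}

\begin{proof}
Suppose there is no such point. By Helly's theorem, some $D$ of these polytopes, say $\ch(Z'_j\cup\{p_j\})$ for $j=1,\dots,D$, have no common point. Then the $Z'_j$ belong to a frame, so one of them has type $k$ by Observation~\ref{obs:type}. The corresponding point $p_j$ is unstable, a contradiction. Each polytope has constant complexity, so $v_k$ can be found by a linear program with $d$ variables and $O(n)$ constraints.
\end{proof}

\begin{restated}[Theorem~\ref{thm:center}, restated]
For fixed $d$, a centerpoint of a multiset $P$ of $n$ points in $\R^d$ can be computed deterministically in time $O(n)$.
\end{restated}

\begin{proof}
If $n$ is below a suitable constant, we use brute force. If the hulls of the large sets have a common point, we return it. Otherwise, we form $P'$ from $P$ by moving every stable point of $A_k$ to $v_k$, for all $k$. By Lemma~\ref{lem:stable}, each $v_k$ receives at least $s:=\lceil n/(2D)\rceil$ points, and only $O(\sqrt\eps\,n)$ points are not moved. We delete $s$ copies of each $v_k$ to obtain $P''$, so that $n/3\le|P''|\le n/2$. We recursively compute a centerpoint $c$ of $P''$ and return it. The running time satisfies $T(n)\le T(n/2)+O(n)$, so it is linear.

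To see that $c$ is a centerpoint of $P$, note first that $c\in\ch(v_1,\dots,v_D)$. Otherwise, some closed halfspace would contain $c$ and none of the $v_k$, and it would hold only $O(\sqrt\eps\,n)<|P''|/D$ points of $P''$. So every closed halfspace $H$ that contains $c$ also contains some $v_k$, and
\[
|H\cap P'|\ge\frac{n-sD}{D}+s=\frac nD .
\]
Now suppose that $|H\cap P|<n/D$. By~\eqref{eq:light}, the set $Z:=Y\setminus H$ is large. If a stable point $p\in A_k$ lies outside $H$, then so does $\ch(Z\cup\{p\})$, and hence so does $v_k$. Thus no point was moved into $H$ from outside. This gives $|H\cap P'|\le|H\cap P|<n/D$, a contradiction.
\end{proof}

\section{Comparison to Earlier Algorithms}\label{sec:comparison}

The table lists the results that are closest to ours, with ceilings omitted. The last two rows concern halfspace depth, and all others concern Tverberg depth.

\begin{center}
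\begin{tabular}{|l|c|c|c|}\hline
\textbf{Algorithm} & \textbf{Running time} & \textbf{Depth} & \textbf{Deterministic}\\\hline
Mulzer--Werner~\cite{MW} & $d^{O(\log d)}n$ & $n/(4D^3)$ & yes\\
Har-Peled--Zhou~\cite{HZ} & $d^{O(\log(d/\delta))}n$ & $(1-\delta)n/(2D^2)$ & yes\\
Hajiaghayi~\cite{Haj} & $(ndL)^{O(1)}$ & $n/D$ & no\\
Theorem~\ref{thm:poly}, $n\ge c_0D^{10}$ & $d^{O(1)}n$ & $\Omega(n/D)$ & yes\\
Proposition~\ref{prop:few} & $(ndL)^{O(1)}$ & $\Omega(n/D)$ & yes\\\hline
Har-Peled--Zhou~\cite{HZ}, fixed $d$ & $O(n\log^2n)$ & $(1-\delta)n/(dD)$ & no\\
Theorem~\ref{thm:fixed}, fixed $d$ & $O(n)$ & $(1-\eps)n/D$ & yes\\\hline
Chan~\cite{Chan}, fixed $d\ge3$ & $O(n^{d-1})$ & maximum & no\\
Theorem~\ref{thm:center}, fixed $d$ & $O(n)$ & $n/D$ & yes\\\hline
\end{tabular}
\end{center}

If we use Theorem~\ref{thm:poly} for $d\ge90$ and Theorem~\ref{thm:fixed} with $\eps=1/2$ for smaller $d$, we get a single algorithm that runs in time $d^{O(1)}n$ and whose depth is at least that of~\cite{MW} for all $n$ and $d$. We have not tried to optimize any constants.

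\section{Conclusion and Outlook}

Deterministic time linear in $n$ suffices for Tverberg depth of the optimal order, with polynomial dependence on $d$. In fixed dimension, it suffices for a $(1-\eps)$ fraction of Tverberg's bound and for an exact centerpoint.

The natural goal is a deterministic algorithm that finds all $\lceil n/(d+1)\rceil$ parts in time $d^{O(1)}n$. We cannot achieve this even for fixed $d$. The reduction of Section~\ref{sec:center} preserves halfspace depth, but a part that uses $v_k$ need not remain valid when $v_k$ is replaced by an input point. More modest goals are to remove the condition $n\ge c_0D^{10}$ from Theorem~\ref{thm:poly}, and to bring its constant close to $1$. Finally, our bounds count arithmetic operations, and the bit complexity of the algorithms remains to be studied.

\end{document}
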